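\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathcal R}
\newcommand{\D}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}

\begin{document}
\title{Finite phylogenetic complexity of all equivariant models}
\author{Claude}
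\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in characteristic zero, the ideal of an equivariant tree model is generated in degree bounded in terms of the number of hidden states alone. The bound depends neither on the tree nor on the finite symmetry group, which may be non-abelian. The same holds for the $p$-th syzygies, for every $p$. On stars we also obtain bounds when the transition matrices are confined to an arbitrary set. The proofs rest on a Noetherianity theorem for tables under insertion of rows and columns.
\end{abstract}
\maketitle

\section{Introduction}
A Markov process on a tree produces a probability distribution on the states observed at the leaves. The Zariski closure of the distributions allowed by a model is a variety of tensors, whose equations are known as phylogenetic invariants. Many standard models are \emph{equivariant} in the sense of Draisma and Kuttler \cite{DK}: a finite group $G$ permutes the states, and the root distribution and the transition matrices must be $G$-invariant. The trivial group gives the general Markov model, and an abelian group acting on itself gives a group-based model. The Jukes--Cantor and Kimura 2-parameter models for DNA come from the non-abelian groups $S_4$ and $D_8$. The variety $X(T)$ of an equivariant model on a tree $T$ is described in Definition \ref{def:model}. We work over an algebraically closed field $K$ of characteristic zero.

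One would like to know whether the equations become more complicated as the tree grows. The following numbers measure this.

\begin{df}[$t_p(X)$, $\psi_p(k)$]
For a closed cone $X$ in a vector space $L$, let $t_p(X)$ be the largest degree in which $\Tor_p^{K[L]}(K[X],K)$ is nonzero, or $0$ if there is none. Thus $t_1(X)$ is the degree in which the ideal of $X$ is generated. Let $\psi_p(k)$ be the supremum of $t_p(X(T))$ over all finite groups, all trees and all equivariant models with at most $k$ hidden states at each inner vertex.
\end{df}

For the group-based model of an abelian group, the supremum of $t_1$ is the phylogenetic complexity of Sturmfels and Sullivant \cite{SS}. Micha\l ek \cite{Mi} proved that it is finite for cyclic groups of prime order and equals $3$ for $\Z_3$. Micha\l ek and Ventura extended finiteness to all abelian groups \cite{MV} and computed the value $4$ for $\Z_2\times\Z_2$ \cite{MV2}. These proofs rely on the varieties being toric, and so does the scheme-theoretic bound for $G$-models in \cite{MiJCTA}. Without this assumption, set-theoretic bounds were found by Draisma and Kuttler for the trivial group \cite{DK2}, and by Draisma and Eggermont for abelian groups \cite{DE}. The latter authors point out that their argument breaks down for non-abelian groups. The problem that remains is posed in \cite{MV}:

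\smallskip
``Obtaining finiteness result on an ideal-theoretic level for equivariant models would be a major achievement (\dots)''.
\smallskip

Our first main theorem solves this problem and bounds the higher syzygies as well.

\begin{thm}\label{thm:main}
The number $\psi_p(k)$ is finite for all $k$ and $p$.
\end{thm}

On stars, the transition matrices need not fill a space of equivariant maps. Let $G$ act on a finite set $B$ and on a finite-dimensional vector space $V$, and let $Z$ be \emph{any} set of equivariant maps $B\to V$. Let $X_n(Z)\subset (V^{\otimes n})^G$ be the closure of the set of tensors
$$\sum_{b\in B}\pi(b)\,\varphi_1(b)\otimes\dots\otimes\varphi_n(b),\qquad \varphi_i\in Z,\quad \pi:B\to K\ \text{ $G$-invariant}.$$

\begin{thm}\label{thm:star}
For every $Z$ and $p$, the numbers $t_p(X_n(Z))$ are bounded independently of $n$.
\end{thm}

With $G$ trivial, this covers stars with a free root distribution and any prescribed family of transition matrices, for instance the symmetric ones, which are mentioned in \cite{DE} as lying outside the equivariant framework. In Corollary \ref{cor:leaves} we also show that the ideal of an equivariant star comes from stars with a bounded number of leaves. The table lists the degree bounds that hold for all trees.

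\medskip
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
 & group-based & equivariant, $G$ abelian & equivariant, any $G$\\
\hline
$p$-th syzygies & Theorem \ref{thm:main} & Theorem \ref{thm:main} & Theorem \ref{thm:main}\\
\hline
generators of the ideal & \cite{Mi,MV} & Theorem \ref{thm:main} & Theorem \ref{thm:main}\\
\hline
the projective scheme & \cite{MiJCTA} & Theorem \ref{thm:main} & Theorem \ref{thm:main}\\
\hline
set-theoretically & \cite{DE} & \cite{DK2,DE} & Theorem \ref{thm:main}\\
\hline
\end{tabular}
\end{center}
\medskip

As in \cite{Mi,MV}, we represent monomials by tables. We keep the rows ordered and take invariants only at the end, a device used by Sam for secants of Veronese varieties \cite{Sam}. One may then insert arbitrary columns as well as arbitrary rows, and the group plays no role in the main step, Theorem \ref{thm:noeth}. Several other ideas are borrowed. Leading terms are combined with Higman's lemma as in \cite{HS,SSn,DO}. The Reynolds operator is used for matrices of bounded rank as in \cite{Dr}. Lemma \ref{lem:descent} is modelled on Green's partial elimination ideals \cite{Gr}. Singling out a most frequent letter goes back to \cite{MV}, bounding syzygies by finite generation of a Koszul complex to \cite{Sn}, and gluing stars by invariant theory to \cite{DK}.

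Our proof gives no explicit value of $\psi_p(k)$, and it says nothing about Gr\"obner bases.

\begin{question}
How fast does $\psi_1(k)$ grow? Do all equivariant models have Gr\"obner bases of degree bounded in terms of $k$?
\end{question}

\section{Definitions}
\begin{df}[Equivariant model \cite{DK}]\label{def:model}
Let $G$ be a finite group and $T$ a tree rooted at an inner vertex $\rho$. Each inner vertex $v$ carries a finite $G$-set $B_v$ of hidden states, and we put $V_v=KB_v$. Each leaf $l$ carries a finite-dimensional $G$-module $V_l$, and $W=\bigotimes_l V_l$. For each vertex $c$ with parent $v$ choose $\varphi_c\in\Hom_G(V_v,V_c)$. Define linear maps $\Psi_v$ on $V_v$ by $\Psi_l=\mathrm{id}$ at the leaves and
$$\Psi_v(b)=\bigotimes_{c\text{ child of }v}\Psi_c(\varphi_c(b)),\qquad b\in B_v.$$
Then $X(T)\subset W^G$ is the closure of the set of all tensors $\sum_{b\in B_\rho}\Psi_\rho(b)$. For a star we write $X(B;V_1,\dots,V_n)$.
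\end{df}

\begin{df}[Grid, table]
Fix $q\ge2$, a finite set of \emph{kinds}, and \emph{marked rows} $\omega_1,\dots,\omega_m$, where $m\ge0$. A \emph{grid} $\Gamma$ consists of a finite ordered set of \emph{ordinary rows}, each having a kind, and a finite ordered set of \emph{columns}. A \emph{cell} is a pair $c=(j,i)$ of an ordinary or marked row and a column. It carries variables $z_{c,0},\dots,z_{c,q-1}$, also called the \emph{letters} $0,\dots,q-1$. The polynomial ring $S(\Gamma)$ in all these variables is graded by the degrees in the individual cells. A \emph{table} is a monomial of degree one in every cell.
\end{df}

\begin{df}[Operation, module]
An \emph{embedding} $e:\Gamma\to\Gamma'$ is a pair of increasing injections, on ordinary rows and on columns, that preserves kinds. Rows, columns and cells of $\Gamma'$ are \emph{old} if they come from $\Gamma$, and \emph{new} otherwise. An \emph{operation} is a pair $(e,g)$, where $g\in S(\Gamma')$ has degree one in each new cell and degree zero in each old cell. Operations are linear in $g$ and compose by $(e',g')(e,g)=(e'e,\,g'\cdot e'(g))$. A \emph{module} is a linear functor from the resulting category to vector spaces.

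Let $P_\Gamma$ be the free module with one generator on $\Gamma$. The module $P=P_\emptyset$ has the tables as a basis, and its quotients are called \emph{algebras}. A family of polynomials \emph{kills} $f\in M(\Gamma)$ if $(e,g)f=0$ whenever $g$ is a multiple of a member of the family.
\end{df}

By \emph{relations} we mean a family of homogeneous polynomials of degree at most one in each cell, stable under embeddings. They define rings $\Omega(\Gamma)=S(\Gamma)/(\text{relations})$, and an algebra $A$, the part of $\Omega$ of degree one in every cell. Two types of relations will be used throughout.

First, $\Alt_r$ consists of the antisymmetrizations, over permutations of the rows, of all tables on a block of $r+1$ ordinary rows and $r+1$ columns. Second, $\delta(j,j')$ consists of the binomials $z_{j,i,a}z_{j',i,b}-z_{j,i,b}z_{j',i,a}$. A product of symbols $\delta$ always means the family of products of such binomials taken in \emph{pairwise distinct columns}. Since two transpositions generate $S_3$, within one column we have
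\begin{equation}\label{eq:triangle}
\delta(j,j'')\cdot(\text{any letter in row }j')\ \subset\ \big(\delta(j,j'),\,\delta(j',j'')\big).
\end{equation}

\begin{exm}
Modulo all $\delta(j,j')$, two tables agree exactly when their columns agree as multisets, that is, when they are compatible in the sense of \cite{Mi}. On a grid with $d$ rows and $n$ columns we get $(\Sym^dK^q)^{\otimes n}$, a graded piece of the coordinate ring of a Segre variety.
\end{exm}

Recall that a quasi-order is a \emph{well-quasi-order} if every infinite sequence has an infinite weakly increasing subsequence. Finite sets with equality and $\mathbb N$ are examples, and the class is closed under finite products. By Higman's lemma \cite{Hi}, the words over a well-quasi-order are well-quasi-ordered by increasing embeddings that weakly increase the entries.

\begin{df}[Tame module]
In a \emph{labelled} grid each ordinary row and each column has a label from a well-quasi-order $Q$. Embeddings of labelled grids must weakly increase the labels. An infinite sequence $f_t\in M(\Gamma_t)$ on labelled grids is \emph{bad} if no term is a linear combination of images of earlier terms. Let $\R$ be a set of words in the kinds. The module $M$ is \emph{tame on $\R$} if, for every $Q$, there is no bad sequence on grids whose rows form words in $\R$. We omit $\R$ when all words are allowed.
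\end{df}

Equivalently, $M$ is Noetherian over each of these categories of labelled grids. Hence tameness passes to submodules, quotients and extensions, and submodules of a tame module are finitely generated. The following result is the core of the article.

\begin{thm}\label{thm:noeth}
Suppose there is one kind and there are no marked rows. Let $M$ be generated by finitely many elements, each killed by $\Alt_r$ and by $\prod_{j<j'}\delta(j,j')$, placed on any $r+1$ new rows and on new columns. Then $M$ is tame.
\end{thm}

\section{Reductions}
We shall dehomogenize in certain cells, called \emph{open}. Each open cell $c$ has a distinguished linear form $h_c$. Three choices will occur:
\begin{enumerate}[(I)]
\item all cells are open, and $h_c=z_{c,0}$;
\item the cells of the marked rows are open, and $h_c=z_{c,0}$;
\item each ordinary row $j$ gets an additional open \emph{color cell}, lying in no column, with variables $\varepsilon_{j,1},\dots,\varepsilon_{j,m}$ and $h_j=\sum_s\varepsilon_{j,s}$. Tables and operations have degree zero in color cells, but relations may involve them.
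\end{enumerate}
An \emph{extended operation} is a pair $(e,g)$ with $g$ homogeneous, whose degree exceeds that of an operation by a vector $\nu\ge0$ supported on open cells. The cells with $\nu_c>0$ are its \emph{poles}. We write $\widehat P_\Gamma$ for the free module over extended operations, and define tameness for such modules as before.

\subsection{Leading terms}
\begin{lem}\label{lem:graded}
Let $M$ be graded by vectors of natural numbers attached to cells or to columns, so that each monomial operation transports degrees along its embedding and adds a fixed vector. If $M$ has a bad sequence, it has a homogeneous one on the same grids.
\end{lem}
\begin{proof}
Order the degrees lexicographically. Successively change each term, modulo the submodule generated by the earlier ones, to make its top degree as small as possible. The top components form a bad sequence, since a relation among them would lower a top degree.
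\end{proof}

Let $M$ be a quotient of $P_{\Gamma_0}$, or a quotient of $\widehat P_{\Gamma_0}$ graded by $\nu$. It is spanned by monomials $(e,u)$. If $\Gamma_0$ is labelled, only label-increasing $e$ are used. A \emph{border rule} assigns to each monomial on a grid $\Gamma$:
\begin{itemize}
\item a set of \emph{border rows}, containing the marked rows and the rows of $e(\Gamma_0)$, and a list of \emph{retained} border rows, both depending only on $\Gamma,e,\nu$;
\item a set of \emph{border columns}, containing the columns of $e(\Gamma_0)$ and all columns with poles, depending only on $\Gamma,e,\nu$ and the factor of $u$ in the border rows that are not retained.
\end{itemize}
The other rows and columns form the \emph{inner grid}, whose marked rows are the retained rows. Thus $u=\theta u'$, where $u'$ is a table on the inner grid. We call $\theta$, together with $e$, the \emph{frame}. The \emph{minimal} border consists of the required rows and columns only, and retains exactly the marked rows.

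\begin{lem}\label{lem:border}
Let $f_t\in M(\Gamma_t)$ be homogeneous with respect to $\nu$, and possibly to a further grading as in Lemma \ref{lem:graded}. Suppose we have a border rule and finitely many pairs $(A^\circ,\R^\circ)$, with $A^\circ$ an algebra tame on $\R^\circ$, such that the frame $\theta$ of every nonzero monomial having the degree of some $f_t$ satisfies:
\begin{enumerate}
\item the numbers of border rows and border columns are uniformly bounded;
\item for one of the pairs, the inner rows can be given kinds forming a word in $\R^\circ$, so that $u'\mapsto\theta u'$ factors through $A^\circ$.
\end{enumerate}
Then the sequence $(f_t)$ is not bad.
\end{lem}
\begin{proof}
Order frames lexicographically: first by $e$, then by the factor in the border rows that are not retained, and then by the remaining factor. Suppose the sequence is bad. Successively change each $f_t$ within its degree, modulo the earlier terms, so that $f_t=\theta_tf_t'+(\text{smaller frames})$ with $\theta_t$ as small as possible.

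Pass to a subsequence in which the pair $(A^\circ,\R^\circ)$ is constant, and so are the numbers, kinds and roles of the border rows and columns. We may also assume that their labels, and the exponents of $\theta_t$ in the cells lying in no inner row or column, weakly increase. Label each inner row by its old label, its old kind, its position relative to the border rows, and the exponents of $\theta_t$ in that row. Label the inner columns likewise.

By tameness of $A^\circ$, some $f_t'$ is a sum of elements $(e',g')f'_s$ with $s<t$. By the choice of labels, $e'$ extends to an embedding $\hat e:\Gamma_s\to\Gamma_t$ matching the borders, and $\hat e(\theta_s)$ divides $\theta_t$. Then $(\hat e,\,g'\theta_t/\hat e(\theta_s))$ is an operation, extended if necessary. It sends $\theta_sf_s'$ to $\theta_t\cdot(e',g')f'_s$, and it sends frames smaller than $\theta_s$ to frames smaller than $\theta_t$. Subtracting these images of the $f_s$ from $f_t$, and keeping the component of the degree of $f_t$, lowers $\theta_t$. This is a contradiction.
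\end{proof}

\begin{cor}\label{cor:finite}
An algebra has no bad sequence with a bounded number of columns, and none with a bounded number of rows.
\end{cor}
\begin{proof}
Put all columns, respectively all rows, in the border, and retain nothing. The inner grids have no cells, so Higman's lemma provides the required tameness.
\end{proof}

In the next lemma $\fa_1,\dots,\fa_l$ are families of polynomials on grids containing $\Gamma$, of degree at most one in each cell. Each member uses a bounded number of new rows and columns, and otherwise only rows and columns of $\Gamma$.

\begin{lem}\label{lem:filt}
Suppose $f\in M(\Gamma)$ is killed by all products $g_1\cdots g_l$, where the $g_t\in\fa_t$ involve only new cells and use disjoint sets of new rows and columns. Then the submodule generated by $f$ has a finite filtration whose $t$-th quotient is generated by finitely many elements, each killed by $\fa_t$ placed on rows and columns that are new for that element.
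\end{lem}
\begin{proof}
Let $M_t$ be generated by the images of $f$ under the operations divisible by such a product $g_1\cdots g_t$. It suffices to take the operations that insert only the rows and columns used by $g_1,\dots,g_t$, so $M_t$ is finitely generated. We have $M_l=0$, and $\fa_t$ maps these generators of $M_{t-1}$ into $M_t$.
\end{proof}

\begin{lem}\label{lem:kernel}
Let $I$ be a submodule of an algebra $A$. If $A/I$ is tame on $\R$, and every element of $I$ generates a submodule tame on $\R$, then $A$ is tame on $\R$.
\end{lem}
\begin{proof}
Write $A/I=P/N$ and consider only grids with rows in $\R$. It suffices to show that $N$ is finitely generated on these grids. Let $P^+$ be spanned by tables with one distinguished column. Let $N^+\subset P^+$ be spanned by the products of a table in the distinguished column with an element of $N$ on the other columns. Lemma \ref{lem:border}, with the distinguished column as the border and $A^\circ=P/N$, shows that $P^+/N^+$ is tame on $\R$.

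Let $\mu:P^+\to P$ forget the distinguished column. The module $\mu^{-1}(N)/N^+$ is finitely generated, and $\mu$ is onto whenever there is a column. So on grids with columns, $N$ is spanned by the images of finitely many elements and by $\mu(N^+)$, which comes from grids with fewer columns. We conclude by induction on the number of columns, starting from Corollary \ref{cor:finite}.
\end{proof}

\subsection{Descent}
Let $\D$ be a $K$-linear category in which each object has a number of columns. Suppose its morphisms have an exhaustive filtration $F_0\subset F_1\subset\cdots$, with $F_aF_b\subset F_{a+b}$ and the identities in $F_0$. Put $D_\Gamma=\Hom(\Gamma,-)$, fix an object $\emptyset$ and let $D=D_\emptyset$. We write $\gr_+$ for the part of the associated graded object in positive degrees.

\begin{lem}\label{lem:descent}
The module $F_0D$ is Noetherian over $F_0\D$, provided that:
\begin{enumerate}[(a)]
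\item $D$ is Noetherian over $\D$;
\item every $\gr_+D_\Gamma$ is Noetherian over $\gr\D$;
\item for some constant $n_1$, every homogeneous morphism $\Gamma\to\Gamma'$ of $\gr\D$ is a sum of compositions $\Gamma\to\Gamma''\to\Gamma'$, where $\Gamma''$ has at most $n_1$ more columns than $\Gamma$ and the second arrow has degree zero;
\item for each $n$, the restriction of $F_0D$ to objects with at most $n$ columns is Noetherian over $F_0\D$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $N\subset F_0D$ be a submodule. By (a), finitely many elements of $N$ generate $\D N$. They define a filtered map $\phi:\Phi\to D$ from a finite sum $\Phi$ of modules $D_\Gamma$. Put
$$\Sigma=\phi^{-1}(F_0D),\qquad L=\phi(\Sigma),\qquad L_a=\phi(\Sigma\cap F_a\Phi).$$
Then $L_0\subset N\subset L$, and $L_0$ is finitely generated. By (b), each $\gr_a\Phi$ with $a\ge1$ is Noetherian over $F_0\D$, and hence so is each $L_a/L_0$. It therefore suffices to show that $L=L_a$ for some $a$.

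For $s\geq0$, the images of $\phi(F_{a+s}\Phi)\cap F_aD$ in $\gr_aD$, for $a\ge1$, form a submodule of $\gr_+D$. These submodules increase with $s$, so by (b) they stabilize at some $s$. Induction on $a$ now gives
\begin{equation}\label{eq:lift}
\phi(\Phi)\cap F_aD\ \subset\ \phi(F_{a+s}\Phi)+F_0D\qquad(a\ge0).
\end{equation}
For $a>s$ let $Y_a\subset\gr_a\Phi$ be the image of $\{g\in F_a\Phi:\phi(g)\in F_{a-s-1}D\}$. By \eqref{eq:lift}, $Y_a$ is exactly the image of $\Sigma\cap F_a\Phi$. The sum $Y=\bigoplus_{a>s}Y_a$ is a $\gr\D$-submodule of $\gr_+\Phi$, so it is finitely generated. By (c), it is generated over $F_0\D$ by its values on objects with at most $n$ columns, for some $n$.

Induction on $a$ shows that $\Sigma$ is generated by $\Sigma\cap F_s\Phi$ and by its values on those objects. By (d), $L$ is generated by $L_s$ and finitely many further elements. Thus $L=L_a$ for some $a$.
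\end{proof}

We apply the lemma as follows. Fix relations, a choice of open cells, $\R$ and $Q$. The objects of $\D$ are the labelled grids with rows in $\R$, and the empty grid. The morphisms to $\Gamma$ are the linear combinations of extended operations $(e,g)$, with $g$ taken in $\Omega(\Gamma)/(h_c-1: c\text{ open})$. They are filtered by $|\nu|=\sum_c\nu_c$. Then $F_0D=A/I$, where $I(\Gamma)$ consists of the elements annihilated in $\Omega(\Gamma)$ by a product of forms $h_c$. Condition (d) holds by Corollary \ref{cor:finite}.

The module $\gr_+D_{\Gamma_0}$ is a quotient of the module $E_{\Gamma_0}$ obtained from the part $\nu\ne0$ of $\widehat P_{\Gamma_0}$ by imposing the relations and setting $h_c=0$ at every pole. So (b) holds if $E_{\Gamma_0}$ is tame on $\R$, and by Lemma \ref{lem:graded} this can be tested on sequences homogeneous in $\nu$. Condition (c) holds if nonzero monomials of the modules $E_{\Gamma_0}$ have poles in at most $n_1$ new columns. Indeed, one first inserts all rows and those columns, and then the remaining columns.

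Once $A/I$ is known to be tame, we finish with Lemma \ref{lem:kernel}. The next lemma helps to describe $I$.

\begin{lem}\label{lem:clone}
Let $c$ be a cell. Let $\lambda_1,\dots,\lambda_N$ be linear maps from the linear forms in $c$ to polynomials not involving $c$, such that $\lambda_t(v)w=\lambda_t(w)v$ in $\Omega(\Gamma)$ for all $v,w$. If $f$ has degree one in $c$, and $v_1\cdots v_Nf=0$ in $\Omega(\Gamma)$ for linear forms $v_t$ in $c$, then $\lambda_1(v_1)\cdots\lambda_N(v_N)f=0$.
\end{lem}
\begin{proof}
For $g$ not involving $c$, send $v_0v_1\cdots v_Ng$ to $v_0\lambda_1(v_1)\cdots\lambda_N(v_N)g\in\Omega(\Gamma)$. The result is unchanged by swapping $v_0$ with any $v_t$, so this defines a linear map on the polynomials of degree $N+1$ in $c$. A relation has degree at most one in $c$, and its letter in $c$ can be placed in the position $v_0$. Hence multiples of relations are sent to zero. Apply the map to $v_1\cdots v_Nf$.
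\end{proof}

\section{Noetherianity for tables of bounded rank}
In this section we prove Theorem \ref{thm:noeth}, by treating three families of algebras in turn. In the first, each row has few nonzero letters. In the second, each row is close to a prescribed marked row. In the third, it is close to one of the marked rows, but we do not know to which. They use the choices (I), (II) and (III) of open cells, respectively.

\subsection{Sparse rows}
Here there are no marked rows. Each kind $\sigma$ has a \emph{capacity} $\ell_\sigma\ge0$ and \emph{ranks} $r_{\sigma,a}\ge0$ for $1\le a<q$. The relations are:
\begin{enumerate}[(S1)]
\item products of $\ell_\sigma$ nonzero letters in distinct columns of a row of kind $\sigma$;
\item for $r_{\sigma,a}+1$ rows of kind $\sigma$ and equally many columns, the antisymmetrization of the table with the letter $a$ on the diagonal and $0$ elsewhere.
\end{enumerate}
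Setting the letter $0$ equal to $1$ turns (S2) into a minor of the matrix $(z_{j,i,a})_{j,i}$.

\begin{prop}\label{prop:sparse}
The algebra $A$ defined by (S1) and (S2) is tame.
\end{prop}
\begin{proof}
We use induction on $\sum_\sigma3^{\ell_\sigma+\sum_ar_{\sigma,a}}$ and open all cells. Let $c=(j,i)$, with $j$ of kind $\sigma$, and let $a\ne0$. A relation (S2) on a block containing $c$ can be written as
\begin{equation}\label{eq:pole}
z_{c,a}\Delta=z_{c,0}\Delta'.
\end{equation}
Here $\Delta$ is the expression (S2) of size $r_{\sigma,a}$ on the complementary block, multiplied by the letter $0$ in the other cells of row $j$ and column $i$ of the block. Let $\fa(c,a)$ be the family of all these $\Delta$.

\smallskip
\emph{Step 1: lowering the parameters.} Consider a module on which (S1) and (S2) vanish. Suppose that each frame has a bounded border and singles out $a$ and a cell $c=(j,i)$ in a border row and a border column. Suppose further that all multiples, with this frame, of members of $\fa(c,a)$ placed on inner rows and columns are zero. We claim that Lemma \ref{lem:border} applies.

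The frame vanishes if $\ell_\sigma=0$ or $r_{\sigma,a}=0$. Otherwise add to the border the fewer than $\ell_\sigma$ columns where row $j$ has a nonzero letter. Split the inner rows of kind $\sigma$ into two kinds. Those with a nonzero letter in column $i$ satisfy (S1) with capacity $\ell_\sigma-1$. The others satisfy (S2) with rank $r_{\sigma,a}-1$, by the assumption on $\fa(c,a)$. The resulting algebra is tame by induction, which proves the claim.

\smallskip
\emph{Step 2: condition (a).} The ring $D(\Gamma)$ is a quotient of a tensor product of determinantal rings, one for each pair $(\sigma,a)$. By the fundamental theorems of invariant theory, this product is the ring of invariants of $\prod\GL_{r_{\sigma,a}}$ in a polynomial ring with boundedly many variables attached to each row and each column. These polynomial rings have no bad sequence: take lexicographic leading monomials, add their exponents to the labels, and apply Higman's lemma to rows and to columns. Applying the Reynolds operator to the coefficients of a relation shows that the invariant rings have none either.

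\smallskip
\emph{Step 3: condition (c).} Consider a nonzero monomial of $E_{\Gamma_0}$ with poles in many new columns, and choose one pole in each. Every pole contains a nonzero letter. Many of the chosen poles share this letter $a$ and the kind $\sigma$ of their row. Draw an arrow from the pole $(j,i)$ to the pole $(j',i')$ if the cell $(j,i')$ contains a nonzero letter. By (S1) the out-degrees are bounded, so we find $r_{\sigma,a}+1$ such poles with no arrows between them.

These poles form the diagonal of a block whose other cells contain the letter $0$. One term of the corresponding relation (S2) divides our monomial, and every other term contains $h_c$ for a pole $c$. So the monomial is zero. Thus the number of new columns with poles is bounded.

\smallskip
\emph{Step 4: condition (b).} Enlarge the minimal border by the row of the first pole $c$. The border is bounded by Step 3. The frame is divisible by some $z_{c,a}$ with $a\neq0$, and $z_{c,0}=0$ in $E_{\Gamma_0}$. By \eqref{eq:pole}, Step 1 applies. Lemma \ref{lem:descent} now shows that $A/I$ is tame.

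\smallskip
\emph{Step 5: the kernel.} Let $f\in I(\Gamma)$, so $f\prod_cz_{c,0}^N=0$ for some $N$. For a cell $c$ of $\Gamma$, choose relations $z_{c,a}\Delta_a=z_{c,0}\Delta_a'$, one for each $a\ne0$, on disjoint sets of new rows and columns. The map
$$\lambda(z_{c,0})=\prod_a\Delta_a,\qquad \lambda(z_{c,a})=\Delta'_a\prod_{b\ne a}\Delta_b$$
satisfies the hypothesis of Lemma \ref{lem:clone}. Using $N$ such maps for each cell, we see that $f$ is killed by a product of families $\fa(c,a)$. By Lemma \ref{lem:filt} and Step 1, $f$ generates a tame submodule. Lemma \ref{lem:kernel} completes the proof.
\end{proof}

\subsection{Rows close to a prescribed marked row}
Now a kind consists of a \emph{color} $s\in\{1,\dots,m\}$ and a capacity from a finite set of nonnegative integers. We write $\ell(j)$ for the capacity of row $j$, and $\mu_s$ for the number of ordinary rows of color $s$. The marked row $\omega_s$ also has color $s$. The relations are:
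\begin{enumerate}[(C1)]
\item $\delta(j,\omega_s)^{\ell(j)}$ for each ordinary row $j$ of color $s$;
\item $\Alt_r$ on ordinary rows of one color.
\end{enumerate}
For $\kappa_1,\dots,\kappa_m\in\frac1q\Z_{>0}$ and a constant $C$, let $\R(\kappa,C)$ consist of the words satisfying
$$\sum_{j\text{ of color }s}\ell(j)\le\kappa_s\mu_s+C\qquad\text{for every }s.$$
For large $\kappa$ and $C=0$ this set contains all words.

\begin{prop}\label{prop:cluster}
The algebra $A$ defined by (C1) and (C2) is tame on every $\R(\kappa,C)$.
\end{prop}
\begin{proof}
We use induction on $q\sum_s\kappa_s$, for all $m$ and $C$ at once. The case $m=0$ is Corollary \ref{cor:finite}. A grid with a row of capacity zero supports no nonzero element, so we ignore such rows. If some $\kappa_s<1$, then $\mu_s$ is bounded. We put all rows of color $s$ in the border, retain the other marked rows, and conclude by Lemma \ref{lem:border} and induction. From now on all $\kappa_s\ge1$. We open the marked cells and write $x_{s,i,a}=z_{\omega_s,i,a}$.

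\smallskip
\emph{Step 1: the kernel.} Fix $\Gamma$. The part of $\Omega(\Gamma)$ of degree one in each ordinary cell is a finitely generated module over $K[x]$. It has a compatible action of $\prod_{s,i}\GL_q$, where the factor $(s,i)$ acts on all cells of color $s$ in column $i$. Its associated primes are stable under this connected group, so each nonzero one contains all variables of some marked cell. Consequently, for large $N$, the space $I(\Gamma)$ consists of the elements annihilated by all monomials of degree $N$ in every marked cell. In particular $I(\Gamma)$ is stable under the group.

For a marked cell $(\omega_s,i)$, take a new row $j$ of color $s$ and $g\in\delta(j,\omega_s)^{\ell(j)-1}$ on new columns. By (C1), the map $\lambda(x_{s,i,a})=g\,z_{j,i,a}$ satisfies the hypothesis of Lemma \ref{lem:clone}. Hence each $f\in I$ is killed by a product of families $\fa_s$, where $\fa_s$ consists of all such $g$ of color $s$.

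Apply Lemma \ref{lem:filt}, and use the minimal border for a generator killed by $\fa_s$. The capacities of all inner rows of color $s$ drop by one, so $\kappa_s$ can be replaced by $\kappa_s-1/q$, with a new constant $C$. By induction and Lemma \ref{lem:border}, $f$ generates a submodule tame on $\R(\kappa,C)$. By Lemma \ref{lem:kernel}, it remains to treat $A/I$.

\smallskip
\emph{Step 2: weights.} The algebra $A/I$ is graded by the number of occurrences of each letter in each column and color. By Lemma \ref{lem:graded} it suffices to consider homogeneous sequences. In each column and color, permute the letters so that $0$ is a most frequent one, and record the permutations in the column labels. This is allowed by Step 1.

Let the \emph{weight} $w_{s,i}$ of a monomial be its total degree in the nonzero letters of color $s$ in column $i$. Our elements now have nonnegative \emph{slacks}
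$$(q-1)(\mu_s+1)-q\,w_{s,i}\ \ge0.$$
We apply Lemma \ref{lem:descent} to the following variant of $\D$. The label of each column includes $m$ slacks in $\mathbb N$, which prescribe its weights. We keep only the morphisms that carry the weights of the source to those of the target. In particular, slacks weakly increase along morphisms. All rings involved are graded by weights, so a relation among homogeneous elements can be replaced by its homogeneous component. Thus (d) still holds, and (a) and (b) may be checked using arbitrary label-increasing extended operations.

\smallskip
\emph{Step 3: condition (a).} In $D$ we have $x_{s,i,0}=1$. In the cells of an ordinary row $j$ of color $s$, use the basis $z_{j,i,0}$ and $z_{j,i,a}-x_{s,i,a}z_{j,i,0}$, for $a\ne0$, as letters. Then (C1) implies (S1), and (C2) implies (S2) with all ranks equal to $r$. So $D$ is a quotient of the tensor product of $K[x]$ with an algebra from Proposition \ref{prop:sparse}. By Lemma \ref{lem:graded} we may consider only elements that are monomials in $x$. Adding the exponents to the column labels, we obtain (a) from that proposition.

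\smallskip
\emph{Step 4: conditions (b) and (c).} Consider a nonzero monomial of $E_{\Gamma_0}$ of the prescribed weight, with a pole $(\omega_s,i)$. It is divisible by some $x_{s,i,a}$ with $a\ne0$, while $x_{s,i,0}=0$. If a row $j$ of color $s$ has the letter $0$ in column $i$, then
\begin{equation}\label{eq:zero}
z_{j,i,0}\,x_{s,i,a}=z_{j,i,0}\,x_{s,i,a}-z_{j,i,a}\,x_{s,i,0}\in\delta(j,\omega_s).
\end{equation}
There are many such rows. If column $i$ is new, the pole contributes at least $2$ to $w_{s,i}$. As the slack is nonnegative, more than $\mu_s/q$ ordinary rows of color $s$ have the letter $0$ in column $i$. If column $i$ is old, its slack has not decreased, so at least a fraction $1/q$ of the new rows of color $s$ have the letter $0$ there.

By \eqref{eq:zero} and (C1), row $j$ has the letter $0$ in fewer than $\ell(j)$ columns with a pole of its color. Double counting shows that, for each color, at most $q\max\ell$ new columns have a pole of that color. This proves (c), and shows that the minimal border is bounded.

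Fix one pole $(\omega_s,i)$. By \eqref{eq:zero}, each inner row of color $s$ with the letter $0$ in column $i$ satisfies (C1) on the inner columns with its capacity lowered by one. There are at least $\mu_s/q-C'$ such rows, where $C'$ depends only on $\Gamma_0$. So the inner rows, with their new capacities, form a word in some fixed $\R(\kappa',C'')$, where $\kappa'$ is obtained from $\kappa$ by lowering $\kappa_s$ by $1/q$. Induction and Lemma \ref{lem:border} give (b).
\end{proof}

\subsection{Rows close to one of the marked rows}
Now there is one kind, and $m,\ell\ge1$. The relations are:
\begin{enumerate}[(M1)]
\item $\prod_{s=1}^m\delta(j,\omega_s)^\ell$ for each ordinary row $j$;
\item $\Alt_r$.
\end{enumerate}

\begin{prop}\label{prop:marked}
The algebra $A$ defined by (M1) and (M2) is tame.
\end{prop}
\begin{proof}
We use induction on $m$, for all $\ell$ at once. The case $m=1$ is contained in Proposition \ref{prop:cluster}. Let $m\ge2$ and $\fc=\prod_{s<t}\delta(\omega_s,\omega_t)^{2\ell-1}$.

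\smallskip
\emph{Step 1: colliding marked rows.} We claim that an element of a quotient of $A$ that is killed by a power of $\fc$, placed on new columns, generates a tame submodule. By Lemma \ref{lem:filt} it suffices to treat a generator killed by (M1), (M2) and a single $\delta(\omega_s,\omega_t)$. Use the minimal border, but do not retain $\omega_t$. By \eqref{eq:triangle}, factors $\delta(j,\omega_s)$ in inner columns can be traded for factors $\delta(j,\omega_t)$. So $\prod_{u\ne t}\delta(j,\omega_u)^{2\ell}$ vanishes on the inner grid. Induction and Lemma \ref{lem:border} prove the claim. In particular the algebra $A/(\fc)$ is tame.

\smallskip
\emph{Step 2: a decomposition.} Let $g\in\fc$, and let $w$ be a product of letters of an ordinary row $j$, one in each column used by $g$. Then
\begin{equation}\label{eq:split}
gw=\sum_{s=1}^m g_s,\qquad g_s\in\Big(\prod_{t\ne s}\delta(j,\omega_t)^\ell\Big),
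\end{equation}
with all $g_s$ of the same degree as $gw$. Indeed, expand $gw$ by \eqref{eq:triangle}. In each resulting term, every pair $s<t$ contributes $\delta(j,\omega_s)^\ell$ or $\delta(j,\omega_t)^\ell$. So at most one index fails to contribute.

\smallskip
\emph{Step 3: descent.} Add open color cells and the relations $\varepsilon_{j,s}\,\delta(j,\omega_s)^\ell$. Condition (c) is trivial, as no column contains a pole.

For (a), multiply by the forms $h_j$ to represent each element of $D$ by a homogeneous polynomial of positive degree in every color cell. Use the minimal border. Each frame contains some $\varepsilon_{j,s}$ for every row $j$, and we give $j$ the least such $s$ as its color. The inner grid then satisfies (C1) and (C2). So (a) follows from Proposition \ref{prop:cluster} and Lemma \ref{lem:border}.

For (b), a frame of $E_{\Gamma_0}$ contains some $\varepsilon_{j,s}$ with $h_j=0$. In \eqref{eq:split} we have $\varepsilon_{j,t}g_u=0$ for $t\ne u$. Therefore
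$$\varepsilon_{j,s}\,gw=\varepsilon_{j,s}\,g_s=h_jg_s=0.$$
So we may take $A^\circ=A/(\fc)$ in Lemma \ref{lem:border}. By Lemma \ref{lem:descent}, $A/I$ is tame.

\smallskip
\emph{Step 4: the kernel.} Let $f\in I(\Gamma)$, and let $\chi$ be any coloring of the ordinary rows of $\Gamma$. Set $\varepsilon_{j,\chi(j)}=1$ and all other color variables to $0$. We see that $f$ lies in the ideal generated by (M1), (M2) and all $\delta(j,\omega_{\chi(j)})^\ell$. For each row $j$ take a decomposition $g^jw^j=\sum_sg^j_s$ as in \eqref{eq:split}, on pairwise disjoint sets of new columns. By (M1),
$$f\prod_jg^jw^j=\sum_\chi f\prod_jg^j_{\chi(j)}=0.$$
So a power of $\fc$ kills $f$. We conclude by Step 1 and Lemma \ref{lem:kernel}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:noeth}}
We show by induction on $m$ that $M$ is tame if its finitely many generators are killed by $\Alt_r$ and by $\prod_{j<j'}\delta(j,j')$ on $m+1$ new rows. For $m=0$, inserting any row kills the generators. Then Lemma \ref{lem:border} applies with inner grids without rows.

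Let $m\geq1$. Apply to the generators all operations that insert $m$ rows and $\binom m2$ columns and are divisible by a member of $\prod_{j<j'}\delta(j,j')$ placed there. The images span a finite-dimensional space; let $M'$ be the submodule they generate. The quotient $M/M'$ is tame by induction.

Consider one of the generators of $M'$, and call its $m$ inserted rows $\omega_1,\dots,\omega_m$. It is killed by $\prod_s\delta(j,\omega_s)$, for every new row $j$ and on new columns. Take its rows and columns as the border, and retain $\omega_1,\dots,\omega_m$. By Proposition \ref{prop:marked} and Lemma \ref{lem:border}, it generates a tame submodule. Hence $M'$ and $M$ are tame.\qed

\section{Bounded phylogenetic complexity for stars}
We first express the coordinate ring of a star through an algebra of tables, and then apply Theorem \ref{thm:noeth} to a Koszul complex.

\begin{proof}[Proof of Theorem \ref{thm:star}]
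We may assume that $q=\dim V\ge2$, since otherwise $X_n(Z)$ is a linear space. Identify the letters with a basis $z_0,\dots,z_{q-1}$ of $V^*$, and put $k=|B|$. On the grid with $d$ rows and $n$ columns, evaluate tables on $Z^n\times B^d$ by
$$z_{j,i,a}\longmapsto z_a(\varphi_i(b_j)).$$
The resulting spaces of functions $A(d,n)$ form an algebra. Among any $k+1$ of the states $b_j$ two coincide. Hence $\Alt_k$ and $\prod_{j<j'}\delta(j,j')$, on $k+1$ rows, vanish in $A$.

Let $W=V^{\otimes n}$ and $U=(W^*)^G$. The group $G\wr S_d=G^d\rtimes S_d$ acts on the span $(W^*)^{\otimes d}$ of the tables, with invariants $\Sym^dU$. It also acts on $A(d,n)$, because the $\varphi_i$ are equivariant. We claim that
\begin{equation}\label{eq:inv}
A(d,n)^{G\wr S_d}=K[X_n(Z)]_d.
\end{equation}
View $F\in\Sym^dU$ as a symmetric multilinear form, and put $v_b=\bigotimes_i\varphi_i(b)$. The value $F(v_{b_1},\dots,v_{b_d})$ depends only on the multiset of the orbits of $b_1,\dots,b_d$. Up to positive integer factors, these values are the coefficients of $F(\sum_b\pi(b)v_b)$, regarded as a polynomial in the values of $\pi$ on the orbits. So $F$ vanishes on $X_n(Z)$ if and only if its image in $A(d,n)$ is zero. Taking invariants is exact, which proves \eqref{eq:inv}.

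Consider the complex
$$C_p(d,n)=\bigoplus_{|J|=p}(W^*)^{\otimes J}\otimes A(d-p,n).$$
Here $J$ runs over the sets of $p$ rows, and $A$ is evaluated on the complementary rows. The differential is the alternating sum of the maps that move one row of $J$ into the second factor. Let operations put new rows into the second factor. This makes $C_\bullet$ a complex of modules. The module $C_p$ is generated by one element on the grid with $p$ rows and no columns, and it satisfies the hypothesis of Theorem \ref{thm:noeth}. So $H_p(C_\bullet)$ is finitely generated.

An operation inserting a single row is null-homotopic: the homotopy puts this row into $J$, with the appropriate sign. Thus every operation that inserts a row acts as zero on homology. It follows that $H_p(C_\bullet)(d,n)=0$ once $d$ exceeds the number of rows of every generator, whatever $n$ is.

Finally, $G\wr S_d$ acts on $C_\bullet(d,n)$, where a permutation also contributes the sign of the reordering of $J$. By \eqref{eq:inv}, the invariants form the Koszul complex $\bigwedge^\bullet U\otimes K[X_n(Z)]$ in degree $d$, up to nonzero scalars in the differentials. Its homology is $\Tor_\bullet^{\Sym U}(K[X_n(Z)],K)_d$.
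\end{proof}

\begin{prop}\label{prop:stars}
There are constants $D(k,p)$ such that $t_p(X(B;V_1,\dots,V_n))\le D(k,p)$ for all finite groups $G$, all $G$-sets $B$ with $|B|\le k$, and all $G$-modules $V_1,\dots,V_n$.
\end{prop}
\begin{proof}
If $G_0$ is the kernel of the action on $B$, the variety coincides with the star for $G/G_0$ with leaves $V_i^{G_0}$. Enlarging the ambient space linearly replaces $\Tor_p$ by a sum of copies of the $\Tor_{p-j}$, shifted in degree by $j$. So we may assume that the action is faithful. This leaves finitely many pairs $(G,B)$, and we fix one.

Let $M_{i,\chi}$ be the multiplicity space of the irreducible module $\chi$ in $V_i$. The Koszul complex $\bigwedge^\bullet U\otimes K[X]$ is a complex of polynomial functors in the spaces $M_{i,\chi}^*$. The ring $K[X]$ embeds in the coordinate ring of $\prod_i\Hom_G(KB,V_i)$. By the Cauchy formula, it involves only Schur functors with at most $k$ rows. Hence $\Tor_p$ involves only Schur functors with at most $k+p$ rows.

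It is therefore enough to treat the case where all $V_i$ equal the module $V$ that contains each $\chi$ exactly $k+p$ times. Then $X=X_n(Z)$ for $Z=\Hom_G(KB,V)$, since $\pi$ can be absorbed in $\varphi_1$. Apply Theorem \ref{thm:star}.
\end{proof}

\begin{cor}\label{cor:leaves}
For fixed $G$ and $B$ there is $n_0$ such that, for all $n>n_0$ and all $V_i$,
$$I\big(X(B;V_1,\dots,V_n)\big)=\sum_{|J|=n_0}I\Big(X\Big(B;(V_i)_{i\in J},\bigotimes_{i\notin J}V_i\Big)\Big).$$
\end{cor}
\begin{proof}
The inclusion $\supset$ is clear. By Proposition \ref{prop:stars}, it suffices to compare the two sides in degrees $d\le D=D(|B|,1)$. There both sides are polynomial functors of degree at most $D$ in each multiplicity space. So we may take all $V_i$ equal to a fixed module $V$ with all multiplicities at least $D$.

Let $N$ be the kernel of $P\to A$, for the algebra $A$ above with $Z=\Hom_G(KB,V)$. By Corollary \ref{cor:finite}, the part of $N$ with at most $D$ rows is generated on grids with at most $n_0$ columns, for some $n_0$. An equation of degree $d\le D$ is thus a sum of products of an element of $N$ on $n_0$ columns $J$ with a table on the other columns. Average each product over $G\wr S_d$. By the argument for \eqref{eq:inv}, the result is an equation of the star in which the leaves outside $J$ are merged.
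\end{proof}

\section{Bounded phylogenetic complexity for all trees}
For the generators of the ideal, Theorem \ref{thm:main} already follows from Proposition \ref{prop:stars} and the theorem of \cite{DK} that $I(X(T))$ is the sum of the ideals of the stars obtained by flattening $T$ at its vertices. Higher syzygies need a further argument, which we now give for all $p$.

Keep the notation of Definition \ref{def:model}, with all $|B_v|\le k$. Put $L_\rho=(\bigotimes_cV_c)^G$, and $L_v=\Hom_G(V_v,\bigotimes_cV_c)$ for the other inner vertices, where $c$ runs over the children. Composing along the tree defines a map
$$\gamma:L=\prod_vL_v\longrightarrow W^G.$$
It is invariant under the reductive group $H=\prod_{v\ne\rho}\Aut_G(V_v)$, the product being over inner vertices. Let $S=K[W^G]$, and let $Y(T)$ be the closure of the image of $\gamma$.

The map $\gamma^*:S\to K[L]^H$ is surjective. Indeed, let $v\ne\rho$ be an inner vertex all of whose children are leaves. The group $\Aut_G(V_v)$ is a product of general linear groups. By the first fundamental theorem, its invariants are the functions on the corresponding space for the tree in which $v$ is turned into a leaf with module $\bigotimes_cV_c$. Now take invariants of the remaining factors of $H$ and use induction. Thus $K[L]^H=K[Y(T)]$, graded by the degree in $L_\rho$.

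\begin{lem}\label{lem:network}
For every $T$ and $p$ we have $t_p(Y(T))\le(k+1)p$.
\end{lem}
\begin{proof}
Put $E_l=V_l$ at the leaves. Working towards the root, choose for each inner vertex $v\ne\rho$ a submodule $E_v\subset\bigotimes_cE_c$. We require the multiplicity of each irreducible $\chi$ in $E_v$ to be the smaller of its multiplicities in $V_v$ and in $\bigotimes_cE_c$. These choices are parametrized by a tower $\mathcal Y$ of Grassmann bundles, with one step for each pair $(v,\chi)$. The image of $\gamma$ is the union of the spaces $(\bigotimes_cE_c)^G$, where $c$ runs over the children of $\rho$.

Let $\eta$ be the dual of the bundle of these spaces, and let $\xi$ be the kernel of $S_1\otimes\mathcal O_{\mathcal Y}\to\eta$. By \cite[Theorem 5.1.2]{We}, there is a complex of graded free $S$-modules
$$F_p=\bigoplus_jH^j\Big(\mathcal Y,\bigwedge\nolimits^{p+j}\xi\Big)\otimes S(-p-j)$$
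with $H_{-i}(F)=H^i(\mathcal Y,\Sym\eta)$ for all $i\in\Z$. We claim that
\begin{equation}\label{eq:bott}
H^j\Big(\mathcal Y,\bigwedge\nolimits^N\xi\Big)\ne0\quad\Longrightarrow\quad j\le \frac{k}{k+1}N.
\end{equation}
Given this, $F_p=0$ for $p<0$, $F_0=S$, and $F_p$ is generated in degrees at most $(k+1)p$. So $F$ resolves the ring of functions on the total space of $\eta^*$. This ring is reduced and is a quotient of $S$, so it equals $K[Y(T)]$, and the lemma follows.

To prove \eqref{eq:bott}, write $0\to\mathcal Q\to\mathcal V\to\mathcal E\to0$ for the tautological sequence of the step $(v,\chi)$. Here $\mathcal E$ is the dual of the multiplicity bundle of $E_v$, and has rank $m\le k$. The bundle $\mathcal V$ is a direct sum of tensor products of bundles $\mathcal E$ from earlier steps, an empty product being trivial. Passing from the $E_c$ to $E_v$ one vertex at a time filters $\xi$ by tensor products of one $\mathcal Q$ with several $\mathcal E$'s. So $\bigwedge^N\xi$ is filtered by products of Schur functors of the $\mathcal Q$'s and $\mathcal E$'s, of total degree $N$ in the $\mathcal Q$'s.

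Push such a product forward one step at a time. By Bott's theorem \cite[Corollary 4.1.9]{We}, for partitions $\alpha,\beta$ the bundle $S_\alpha\mathcal E\otimes S_\beta\mathcal Q$ has at most one nonzero direct image. It is a Schur functor of $\mathcal V$ indexed by a partition, and its cohomological degree is the number of pairs $(a,b)$ with $a\le m$ and $\beta_b>\alpha_a+m-a+b$. Each nonzero part $\beta_b$ occurs in at most $\min(k,\beta_b-1)\le\frac k{k+1}\beta_b$ such pairs. A Schur functor of $\mathcal V$ is a sum of products of Schur functors of earlier $\mathcal E$'s, so the argument can be repeated without changing the degree in the earlier $\mathcal Q$'s. Summing over all steps gives \eqref{eq:bott}.
\end{proof}

\begin{lem}\label{lem:cov}
Let $a_v\ge0$ be integers with sum $a$, and let
$$M=\Big(K[L]\otimes\bigotimes_v(L_v^*)^{\otimes a_v}\Big)^H,$$
graded by the total degree in $L_\rho^*$. Then $\Tor_i^S(M,K)$ lies in degrees at most $(k+1)i+a$.
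\end{lem}
\begin{proof}
Attach to each inner vertex $v$ a new leaf with the trivial module $K^{a_v+1}$. In the resulting tree $T'$, the space $L_v$ is replaced by $a_v+1$ copies of itself. Grade $K[Y(T')]$ and its ambient polynomial ring $S'$ by $\mathbb N^a$, using the degrees in the additional copies. Then $M$ is the component of $K[Y(T')]$ of multidegree $(1,\dots,1)$.

The ring $S'$ is a polynomial ring over $S$ in variables of nonzero multidegree. So each component of $S'$ of multidegree at most $(1,\dots,1)$ is a free $S$-module generated in degrees at most $a$. Take the component $(1,\dots,1)$ of the minimal free resolution of $K[Y(T')]$ and apply Lemma \ref{lem:network}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X_v\subset L_v$ be the star with hidden states $B_v$, whose leaves carry the modules $V_c$ of the children of $v$ and, if $v\ne\rho$, also $V_v^*$. The product $\prod_vX_v$ is $H$-stable. Its image under $\gamma$ has closure $X(T)$, since the map on the leaf $V_v^*$ can be absorbed in $\varphi_v$. As $\gamma^*$ is surjective and $H$ is reductive,
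$$K[X(T)]=\Big(\bigotimes_vK[X_v]\Big)^H.$$

Take $H$-equivariant minimal free resolutions of the rings $K[X_v]$ over $K[L_v]$. Their terms are $K[L_v]\otimes\tau_{v,j}$, with $\tau_{v,0}=K$. By Proposition \ref{prop:stars}, for $j\le p$ the space $\tau_{v,j}$ lies in degrees at most $D=\max_{j\le p}D(k,j)$. Its part of degree $a$ is a subquotient of $\bigwedge^jL_v^*\otimes K[X_v]_{a-j}$, and hence a direct summand of $(L_v^*)^{\otimes a}$.

Tensor these resolutions over $K$ and take $H$-invariants. We obtain a resolution $N_\bullet$ of $K[X(T)]$ by graded $S$-modules. In each summand of $N_j$, at most $j$ vertices contribute a positive homological degree. So for $j\le p$, the module $N_j$ is a sum of direct summands of modules as in Lemma \ref{lem:cov}, with $a\le jD$. Finally, $\Tor_p^S(K[X(T)],K)$ is filtered by subquotients of the spaces $\Tor_i^S(N_j,K)$ with $i+j=p$. Therefore
$$t_p(X(T))\le p\,(k+1+D),$$
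and the right-hand side depends only on $k$ and $p$.
\end{proof}

\end{document}
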